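\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=25mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{setting}[thm]{Setting}
\newtheorem{example}[thm]{Example}
\newtheorem*{nc}{Notation and convention}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}\newcommand{\cV}{\mathcal V}
\newcommand{\bZ}{\mathbb Z}\newcommand{\bC}{\mathbb C}
\newcommand{\mfm}{\mathfrak m}\newcommand{\mfp}{\mathfrak p}
\renewcommand{\L}{\Lambda}
\newcommand{\Db}{\mathsf D^{\rm b}}\newcommand{\Kb}{\mathsf K^{\rm b}}
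\newcommand{\Lot}{\otimes^{\mathbf L}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\depth}{depth}\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\coh}{\mathsf{coh}}\DeclareMathOperator{\per}{\mathsf{per}}
\DeclareMathOperator{\Fl}{\mathsf{fl}}\DeclareMathOperator{\md}{\mathsf{mod}}
\DeclareMathOperator{\proj}{\mathsf{proj}}\DeclareMathOperator{\Filt}{\mathsf{Filt}}

\begin{document}
\title[Classifying $t$-structures for flops and Kleinian singularities]{Classifying $t$-structures over the noetherian algebras of flops and Kleinian singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\L$ be the noetherian algebra attached to a $3$-fold flopping contraction, or to the minimal resolution of a Kleinian singularity.
We classify all bounded $t$-structures, and more generally all bounded preaisles, in the derived category of finite length $\L$-modules.
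Up to mutation functors, every bounded $t$-structure is a perverse coherent $t$-structure on a birational model, tilted by a slope along some of the exceptional curves.
As consequences, we classify the bricks without negative self-extensions, and we show that every silting complex of $\L$ is an iterated mutation of a shift of $\L$.
We also prove a reduction theorem for bounded preaisles over noetherian algebras.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Torsion classes and silting complexes are two means of producing $t$-structures on a derived category.
Torsion classes give the $t$-structures within one step of the standard one \cite{HRS}, and over a finite dimensional algebra the functorially finite torsion classes correspond to $2$-term silting complexes \cite{AIR}.
Kimura \cite{K} carried this theory over to a noetherian algebra $\L$ over a complete local ring $(R,\mfm)$.
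He showed that the $2$-term silting complexes of $\L$, and the torsion classes of the category $\Fl\L$ of finite length modules, can be computed over $\L/\mfm\L$.

Behind these results lies the problem of finding \emph{all} bounded $t$-structures and \emph{all} silting complexes.
In this paper we solve it for two families that motivate the theory: preprojective algebras of extended Dynkin type, and the algebras attached to flops by Van den Bergh \cite{V}.

\begin{setting}\label{setting}
Let $(R,\mfm)$ be a complete local $\bC$-algebra with residue field $\bC$, and let $X\to\Spec R$ be either
\begin{itemize}
\item[(a)] a $3$-fold flopping contraction, where $X$ has at worst Gorenstein terminal singularities, or
\item[(b)] the minimal resolution of a Kleinian singularity.
\end{itemize}
The reduced closed fibre $Z$ is a union of curves $C_1,\dots,C_n\simeq\mathbb P^1$, with generic points $\eta_1,\dots,\eta_n$.
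Let $\cD=\cD(X)\subset\Db(\coh X)$ consist of the complexes supported on $Z$.
By \cite{V} there is a module-finite $R$-algebra $\L$ with $\Db(\coh X)\simeq\Db(\md\L)$, and $\cD$ corresponds to the complexes with finite length cohomology.
\end{setting}

The following was known about $\cD$.
\begin{itemize}
\item[(i)] Hara and Wemyss \cite{HaW} classified bounded $t$-structures and bricks in the subcategory of complexes with zero derived pushforward; see also \cite{BDL}. That subcategory is governed by a finite hyperplane arrangement, whereas $\cD$ is governed by an affine one.
\item[(ii)] Shimpi \cite{Sh} classified the torsion classes and bricks of $\Fl\L$, and hence the $t$-structures on $\cD$ within one step of the standard one. He presents this as a first step towards describing all $t$-structures and spherical objects.
\item[(iii)] Spherical objects of $\cD$ were classified for surfaces of type $A$ by Ishii and Uehara \cite{IU}, and for the conifold by Keating and Smith \cite{KS}.
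\end{itemize}

To state our answer, call a subcategory $\cU\subset\cD$ a \emph{preaisle} if it is closed under extensions, direct summands and $[1]$.
It is \emph{bounded} if $\cD^{\le -a}\subset\cU\subset\cD^{\le a}$ for some $a$.
A $t$-structure on $\cD$ is bounded exactly when its aisle is a bounded preaisle, because $\Fl\L$ has only finitely many simple objects.

\begin{dfn}\label{dfn-datum}
A \emph{datum} on $X$ is a triple $(p,I,b)$ as follows.
\begin{itemize}
\item $I$ is a subset of $\{1,\dots,n\}$. We put $C_I=\bigcup_{i\in I}C_i$.
\item $p$ is a bounded $\bZ$-valued function on the points of the scheme $Z$. For $x\in C_i$ it satisfies $p(x)\ge p(\eta_i)$, with equality if $i\in I$.
\item $b=(b_i)_{i\in I}$ are real numbers which, together with $1$, are linearly independent over $\mathbb Q$.
\end{itemize}
Thus $p$ has a constant value $p(E)$ on each connected component $E$ of $C_I$.
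Let $\cU(p,I,b)$ consist of the $M\in\cD$ satisfying the following conditions.
\begin{itemize}
\item[(U1)] $H^j(M)_z=0$ for every point $z$ and every $j>p(z)$.
\item[(U2)] For each component $E$ of $C_I$, every nonzero quotient $F$ of $H^{p(E)}(M)$ supported on $E$ has
\[\deg_bF:=\chi(F)+\sum_{i\in I}b_i\length F_{\eta_i}>0.\]
\end{itemize}
\end{dfn}

A \emph{model} $(W,\Phi)$ consists of an iterated flop $W$ of $X$ (with $W=X$ for surfaces) and an equivalence $\Phi:\cD(W)\to\cD$ composed of mutation functors.
A \emph{standard heart} is the image, under mutation functors, of the category of finite length modules over an iterated mutation of $\L$.
See Subsection \ref{ss-known} for details.

\begin{thm}[Theorems \ref{thm-main} and \ref{thm-aisle}]\label{intro-main}
In Setting \ref{setting} the following statements hold.
\begin{itemize}
\item[(a)] The bounded preaisles of $\cD$ are exactly the subcategories $\Phi\,\cU(p,I,b)$, where $(W,\Phi)$ is a model and $(p,I,b)$ is a datum on $W$.
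\item[(b)] Such a preaisle is the aisle of a $t$-structure if and only if $p(x)\le p(\eta_i)+1$ for all $i$ and all $x\in C_i$.
\item[(c)] In that case the heart has finite length if and only if $I=\{1,\dots,n\}$, and then it is a shift of a standard heart.
\end{itemize}
\end{thm}

The list is larger than the one obtained by applying mutation functors and shifts to (ii); see Example \ref{ex-chain}.
Allowing preaisles which are not aisles is essential for the proof, and it also gives a classification of objects.

\begin{thm}[Theorem \ref{thm-brick}]
Let $S\in\cD$ satisfy $\End(S)=\bC$ and $\Hom(S,S[j])=0$ for $j<0$.
Then, up to shift, $S$ is either a simple object of a standard heart, or $\Phi(\cO_x)$ for a model $(W,\Phi)$ and a closed point $x\in W$.
\end{thm}

\begin{cor}[Corollary \ref{cor-silting}]
Every basic silting complex in $\Kb(\proj\L)$ is obtained from a shift of $\L$ by finitely many irreducible mutations.
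\end{cor}

Corollary \ref{cor-whole} shows that bounded $t$-structures on the whole of $\Db(\md\L)$ are also given by (U1) and (U2).
In Section \ref{s-reduction} we extend the reduction theorem \cite[Theorem 5.4]{K}, for a regular element, from torsion classes to bounded preaisles (Theorem \ref{thm-reduction}).

We briefly explain the proof.
The method of \cite{HaW} shortens a complex by mutations, and it terminates because the arrangement is finite.
We do not shorten anything.
Instead we consider the following property of a preaisle $\cU$: on some model, every shift of every skyscraper sheaf lies in $\cU$ or in $\cU^\perp$.
This property forces $\cU$ to come from a datum (Proposition \ref{prop-form}).
It is also inherited by every preaisle between $\cU$ and $\cU[-1]$, after a change of model (Proposition \ref{prop-step}).
Every bounded preaisle is reached in finitely many such steps.

The external input is the wall-crossing theory of Iyama and Wemyss \cite{IW} and Hirano and Wemyss \cite{HiW}, recalled in Proposition \ref{prop-known}.
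Condition (U1) and the inequality in Theorem \ref{intro-main}(b) come from the theory of perverse coherent sheaves \cite{AB}; see also \cite{AJS}.
Chains of simple tilts are used as in \cite{DIJ}, and their limits in the hyperplane of the imaginary root were studied in \cite{Sh}.
We do not use the classification in \cite{Sh}.

\begin{nc}
Subcategories are full and closed under isomorphisms.
The symbols $H^j$, $\tau_{\ge a}$ and $\cD^{\le a}$ refer to the $t$-structure with heart $\coh_ZX$, the coherent sheaves supported on $Z$.
The letter $x$ denotes a closed point, and $\cO_x$ is its skyscraper sheaf.
We put $\cU^\perp=\{M\mid\Hom(\cU,M)=0\}$, and $\cA*\cA'$ consists of the $M$ admitting a triangle $A\to M\to A'\to A[1]$ with $A\in\cA$ and $A'\in\cA'$.
The \emph{cocone} of a morphism is its cone shifted by $[-1]$.

A \emph{heart} $\cA$ is the heart of a bounded $t$-structure, and $\cU_\cA\supset\cA$ is the corresponding aisle.
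If $\cA$ is noetherian, the preaisles between $\cU_\cA$ and $\cU_\cA[-1]$ are the aisles $\cU_\cA*\cT[-1]$ for the torsion pairs $(\cT,\cF)$ of $\cA$, and the corresponding heart is $\cF*\cT[-1]$; see \cite{HRS}.
\end{nc}

\section{Standard hearts and geometric hearts}\label{s-hearts}
This section compares the hearts coming from algebras with those coming from birational models.

\subsection{Mutation and alcoves}\label{ss-known}
The group $K=K_0(\cD)$ is free on the classes $[\cO_{C_i}]$ and the class $\delta$ of a skyscraper sheaf.
For $t=0,1$ put
\[\Theta_t=\{\xi\in\Hom(K,\mathbb R)\mid\xi(\delta)=t\}.\]
We call $\xi\in\Theta_1$ \emph{generic} if it is injective on $K$, and $\theta\in\Theta_0$ \emph{generic} if its kernel on $K$ is $\bZ\delta$.

For a heart $\cH$ of finite length, let $c(\cH)$ be the set of $\xi\in\Theta_1$ which are positive on all simple objects of $\cH$.
For a simple object $S$, the \emph{upper tilt} of $\cH$ at $S$ has aisle $\cU_\cH*(\Filt S)[-1]$, and the \emph{lower tilt} has aisle $\cU_\cH\cap{}^\perp S$.
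The upper tilt has $S[-1]$ as a simple object, and its lower tilt at $S[-1]$ is $\cH$.

We have $\L=\End_R(N_X)$ for a basic reflexive $R$-module $N_X$.
The category $\Fl\L$ corresponds to a heart $\per X$ of perverse sheaves, whose aisle lies between $\cD^{\le-1}$ and $\cD^{\le0}$ \cite{V}.
Mutating an indecomposable summand of $N_X$ gives a new module, together with a tilting module which defines a derived equivalence between the two endomorphism algebras.
This is the \emph{mutation functor}, and the construction can be iterated \cite[\S2]{HiW}.
For surfaces, $\L$ is a completed preprojective algebra, mutation does not change it, and the mutation functors and their inverses are the spherical twists along the simple modules and their inverses.

A \emph{standard heart} is the image of $\Fl\End_R(L)$ under a composite of mutation functors and their inverses, where $L$ is an iterated mutation of $N_X$.
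Suppose that $L$ is the reflexive product of $N_W$ with a reflexive module of rank one, where $W$ is obtained from $X$ by flops of irreducible curves.
Then $\End_R(L)=\End_R(N_W)$, so the composite gives an equivalence $\Phi:\Db(\coh W)\to\Db(\coh X)$ which restricts to $\cD(W)\simeq\cD$ and preserves $\delta$.
We call $(W,\Phi)$ a \emph{model} and $\cG=\Phi(\coh_ZW)$ a \emph{geometric heart}.

When $\cG$ is fixed, we regard its objects as sheaves on $W$, and we use the notation of the introduction on $W$.
The objects $\cO_x$ are the \emph{points} of $\cG$.
We call $\theta\in\Theta_0$ \emph{ample} (resp.\ \emph{nef}) for $\cG$ if $\theta(\cO_{C_i})>0$ (resp.\ $\ge0$) for all $i$.
A nef $\theta$ is nonnegative on $\cG$.

\begin{prop}\label{prop-known}
The following statements hold.
\begin{itemize}
\item[(a)] The upper and lower tilts of a standard heart at a simple object are standard.
\item[(b)] There is a locally finite hyperplane arrangement in $\Theta_1$ such that, for every standard heart $\cH$, the set $c(\cH)$ is one of its open chambers, called \emph{alcoves}. The facets of $c(\cH)$ are given by $\xi(S)=0$ for the simple objects $S$ of $\cH$. Both tilts at $S$ have the alcove on the other side of this facet.
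\item[(c)] There are a full lattice in $\Theta_0$, a finite arrangement of rational linear hyperplanes in $\Theta_0$, and an alcove $c_\sigma$ for each of its open chambers $\sigma$, with the following property. Every standard heart whose alcove is a lattice translate of $c_\sigma$ equals $\Phi(\per W)$ for a model $(W,\Phi)$ with ample cone $\sigma$.
\end{itemize}
\end{prop}

For $3$-folds this is contained in \cite{IW,W,HiW}; see also \cite[\S3]{Sh}.
There the alcoves correspond to the iterated mutations of $N_X$, the $c_\sigma$ correspond to the modules $N_W$, and the lattice is $\operatorname{Pic}X$, acting by reflexive products.
For surfaces see \cite{B,IR}; the arrangements are those of the affine and the finite root system, and the lattice is the root lattice.

Setting \ref{setting} is stable under localization in the following sense.
Let $E$ be a connected union of exceptional curves on a model $W$.
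Let $\cD_E$ and $\cG_E$ consist of the complexes and the sheaves supported on $E$.
Contracting $E$ and completing at its image gives a morphism $W_E\to\Spec R_E$ as in Setting \ref{setting}, and $\cD(W_E)\simeq\cD_E$ compatibly with sheaves.
So all our statements apply to $\cD_E$, in which $\cG_E$ is a geometric heart.

\subsection{Tilting a geometric heart by a slope}
Let $\cG$ be a geometric heart and $\xi\in\Theta_1$.
Let $\cT_\xi$ consist of the sheaves $F\in\cG$ such that $\xi$ is positive on every nonzero quotient of $F$.
Since $\cG$ is noetherian, this is part of a torsion pair $(\cT_\xi,\cF_\xi)$, and we obtain a heart
\[\cG_\xi=\cF_\xi[1]*\cT_\xi.\]
Note that $\cT_\xi$ contains all points, and that it contains $\cO_{C_i}(m)$ if and only if $\xi(\cO_{C_i}(m))>0$.

\begin{lem}\label{lem-slope}
Let $\cG$ be a geometric heart.
\begin{itemize}
\item[(a)] If $\cH$ is standard and $\cU_\cG[1]\subset\cU_\cH\subset\cU_\cG$, then $\cH=\cG_\xi$ for every $\xi\in c(\cH)$.
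\item[(b)] If $\xi$ lies in an alcove $c$, then $\cG_\xi$ is standard with alcove $c$. The hearts obtained from adjacent alcoves are tilts of each other at their common facet.
\end{itemize}
\end{lem}
\begin{proof}
(a) We have $\cH=\cF[1]*\cT$ for a torsion pair $(\cT,\cF)$ of $\cG$.
The function $\xi$ is positive on the nonzero objects of $\cT$ and negative on those of $\cF$.
Hence $\cT=\cT_\xi$.

(b) The heart $\Phi(\per W)$ satisfies the hypothesis of (a).
Suppose that $\cH$ satisfies it, and let $S\in\cH$ be simple.
Then $S$ lies in $\cG[1]$ or in $\cG$.
In the first case the upper tilt at $S$ satisfies the hypothesis, and in the second case the lower tilt does.
Any two alcoves are joined by a sequence of adjacent alcoves, so the assertion follows from (a) and Proposition \ref{prop-known}.
\end{proof}

\begin{lem}\label{lem-model}
Let $\cH$ be a standard heart and $\theta\in\Theta_0$.
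There is a geometric heart $\cG$ such that $\theta$ is nef for $\cG$ and $\cH=\cG_\xi$ for $\xi\in c(\cH)$.
If $\theta$ is generic, then it is ample for $\cG$.
\end{lem}
\begin{proof}
Take a chamber $\sigma$ as in Proposition \ref{prop-known}(c) whose closure contains $\theta$.
If $\theta$ is generic, then $\theta\in\sigma$.
Choose $\xi\in c(\cH)$ and $\xi'$ in a lattice translate of $c_\sigma$ such that $\xi'-\xi\in\sigma$ and the segment from $\xi$ to $\xi'$ crosses only facets.
Let $c_0,\dots,c_r$ be the alcoves along the segment.
Taking the upper tilt at each crossing gives standard hearts $\cH=\cH_0,\dots,\cH_r$ with $c(\cH_i)=c_i$.

By Proposition \ref{prop-known}(c) and Lemma \ref{lem-slope}(a), $\cH_r=\cG_{\xi'}$ for a geometric heart $\cG$ with ample cone $\sigma$.
Pick $\xi_i\in c_i$ on the segment.
Since $\xi_i-\xi_{i-1}$ is ample, $\cT_{\xi_{i-1}}\subset\cT_{\xi_i}$.
By Lemma \ref{lem-slope}(b), $\cG_{\xi_{i-1}}$ is therefore the lower tilt of $\cG_{\xi_i}$ at the common facet.
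Descending induction gives $\cH_i=\cG_{\xi_i}$ for all $i$.
\end{proof}

\begin{lem}\label{lem-chain}
Let $\cH$ be a standard heart and $\cU$ a preaisle with $\cU_\cH\subset\cU\subset\cU_\cH[-1]$.
There is a sequence of standard hearts $\cH=\cH_0,\cH_1,\dots$ with strictly increasing aisles contained in $\cU$, such that one of the following holds.
\begin{itemize}
\item[(i)] The sequence is finite, and its last aisle is $\cU$.
\item[(ii)] The sequence is infinite, and every sequence $\xi_i\in c(\cH_i)$ is unbounded.
\end{itemize}
\end{lem}
\begin{proof}
If $\cU_{\cH_i}\ne\cU$, then $\cU$ corresponds to a nonzero torsion class of $\cH_i$.
This class contains a simple object, and we let $\cH_{i+1}$ be the upper tilt at it.
Each $\cH_i$ equals $\cF_i*\cT_i[-1]$ for a torsion pair $(\cT_i,\cF_i)$ of $\cH$.
For $i<j$ there is a nonzero object of $\cF_i\cap\cT_j$.
The elements of $c(\cH_i)$ are positive on it, and those of $c(\cH_j)$ are negative.
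So the alcoves are pairwise distinct, and only finitely many of them meet a given bounded set.
\end{proof}

\section{Torsion pairs and stable objects}\label{s-stable}
The aim of this section is to find, for a torsion pair of a standard heart, a geometric heart each of whose points is torsion or torsion free.

Let $\cH$ be a standard heart and $\theta\in\Theta_0$.
As in \cite{Kin}, an object $M\in\cH$ is \emph{$\theta$-semistable} if $\theta(M)=0$ and $\theta\ge0$ on all subobjects of $M$.
These objects form an abelian subcategory, whose simple objects are called \emph{$\theta$-stable}.

If $\cH=\cG_\xi$ with $\xi$ generic, and $E$ is a connected union of curves, put
\[\cH_E=\cH\cap\cD_E=(\cG_E)_\xi.\]
This is a standard heart of $\cD_E$ by Lemma \ref{lem-slope}.
Let $\cH_x$ be the category of sheaves supported at $x$.

\begin{lem}\label{lem-ss}
Let $\cH=\cG_\xi$ with $\xi$ generic, let $\theta$ be nef for $\cG$, and put $I=\{i\mid\theta(\cO_{C_i})=0\}$.
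Then the category of $\theta$-semistable objects of $\cH$ is
\[\bigoplus_E\cH_E\oplus\bigoplus_{x\notin C_I}\cH_x,\]
where $E$ runs over the connected components of $C_I$.
\end{lem}
\begin{proof}
The displayed category consists of the $M\in\cH$ with $\theta(H^{-1}M)=\theta(H^0M)=0$.
If $M$ is semistable, its subobject $H^{-1}(M)[1]$ gives $\theta(H^{-1}M)\le0$.
Hence $\theta(H^{-1}M)=0$, and then $\theta(H^0M)=0$.
Conversely, suppose that both numbers vanish, and let $M'\subset M$ be a subobject.
Then $H^{-1}(M')\subset H^{-1}(M)$, so $\theta(M')=\theta(H^0M')\ge0$.
\end{proof}

Combining this with Lemma \ref{lem-model}, in the case $I=\emptyset$, gives the following.

\begin{cor}\label{cor-points}
If $\cH$ is standard and $\theta$ is generic, then the $\theta$-stable objects of $\cH$ are the points of a geometric heart.
\end{cor}

\begin{lem}\label{lem-glue}
In the situation of Lemma \ref{lem-ss}, choose a generic parameter $\theta_E$ for each $\cD_E$.
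There is a generic $\theta'\in\Theta_0$ such that every $\theta'$-stable object of $\cH$ is either $\cO_x$ with $x\notin C_I$, or a $\theta_E$-stable object of some $\cH_E$.
\end{lem}
\begin{proof}
Since $\cH$ has finite length, only finitely many classes $\alpha\in K$ occur for subobjects of objects of class $\delta$.
The values on the $\cO_{C_i}$ are coordinates on $\Theta_0$.
So we can choose a generic $\theta'$ whose restriction to each $\cD_E$ is a small positive multiple of $\theta_E$, and which is so close to $\theta$ that $\theta(\alpha)<0$ implies $\theta'(\alpha)<0$ for all these $\alpha$.

A $\theta'$-stable object $P$ has class $\delta$ by Corollary \ref{cor-points}, so it is $\theta$-semistable.
Being indecomposable, it lies in one summand in Lemma \ref{lem-ss}.
If $P\in\cH_x$, then $P=\cO_x$.
If $P\in\cH_E$, then its subobjects in $\cH_E$ are subobjects in $\cH$, so $P$ is $\theta_E$-stable.
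\end{proof}

\begin{prop}\label{prop-torsion}
Let $(\cT,\cF)$ be a torsion pair of a standard heart $\cH$.
There is a generic $\theta\in\Theta_0$ such that every $\theta$-stable object lies in $\cT$ or in $\cF$.
\end{prop}
\begin{proof}
We use induction on the number of curves.
Apply Lemma \ref{lem-chain} to $\cU=\cU_\cH*\cT[-1]$, and choose $\xi_i\in c(\cH_i)$.

Suppose that the sequence ends with $\cH_r=\cF*\cT[-1]$.
Alcoves are open, so we can find $\xi\in c(\cH)$ such that $\theta=\xi_r-\xi$ is generic.
The function $\xi_r=\theta+\xi$ is positive on the nonzero subobjects of a $\theta$-stable object, and negative on the nonzero objects of $\cT$.
Thus every $\theta$-stable object lies in $\cF$.

Suppose that the sequence is infinite.
A subsequence of $\xi_i/\|\xi_i\|$ converges to a nonzero $\theta\in\Theta_0$.
Since $\cF\subset\cH_i$ for all $i$, we have $\theta\ge0$ on $\cF$.
Let $M$ be $\theta$-semistable, with torsion part $M'$.
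Then $\theta(M/M')$ is both nonnegative and nonpositive, so $M'$ and $M/M'$ are $\theta$-semistable.
Hence $(\cT,\cF)$ restricts to a torsion pair of the category of $\theta$-semistable objects.

Take $\cG$ as in Lemma \ref{lem-model}.
The torsion pair restricts to each summand in Lemma \ref{lem-ss}.
In particular $\cO_x$ lies in $\cT$ or in $\cF$ for $x\notin C_I$.
As $\theta\ne0$, each component $E$ has fewer than $n$ curves.
By induction there is a generic $\theta_E$ such that every $\theta_E$-stable object of $\cH_E$ lies in $\cT$ or in $\cF$.
Lemma \ref{lem-glue} now gives the required parameter.
\end{proof}

\section{Classification of bounded preaisles}\label{s-main}
In this section we prove Theorem \ref{intro-main}(a).
We say that a preaisle $\cU$ \emph{sorts} an object $P$ if every shift of $P$ lies in $\cU$ or in $\cU^\perp$.

\subsection{The preaisle of a datum}
Fix a geometric heart $\cG$ and a datum $(p,I,b)$ on its model.
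Extend $\deg_b$ to a generic $\xi\in\Theta_1$, and put $\cH=\cG_\xi$.
The \emph{blocks} of the datum are the finite length abelian categories
\[\cH_E[-p(E)]\quad(E\text{ a component of }C_I),\qquad\cH_x[-p(x)]\quad(x\notin C_I).\]
Distinct blocks have disjoint supports.

\begin{lem}\label{lem-block}
The subcategory $\cU=\cU(p,I,b)$ is a bounded preaisle.
For each block $\cN$ the following statements hold.
\begin{itemize}
\item[(a)] $\cN\subset\cU$ and $\cN[-1]\subset\cU^\perp$.
\item[(b)] Every morphism $M\to N$ with $M\in\cU$ and $N\in\cN$ factors through a subobject $N'\subset N$ in $\cN$ such that the cocone of $M\to N'$ lies in $\cU$.
\end{itemize}
\end{lem}
\begin{proof}
For $M\in\cD$, Nakayama's lemma gives
\begin{equation}\label{eq-top}
\sup\{j\mid H^j(M)_x\ne0\}=\sup\{j\mid\Hom(M,\cO_x[-j])\ne0\}.
\end{equation}
If $H^j(M)$ vanishes on $E$ for all $j>e$, then
\begin{equation}\label{eq-quot}
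\Hom(M,F[-e])=\Hom(H^e(M),F)\qquad\text{for }F\in\cG_E.
\end{equation}
Condition (U2) says that $H^{p(E)}(M)$ has no nonzero map to $\cF_\xi\cap\cG_E$.
Since $\cH_E$ contains the points of $E$, it follows that $M\in\cU$ if and only if
\begin{itemize}
\item $\Hom(M,\cN[-j])=0$ for all blocks $\cN$ and all $j>0$, and
\item $H^j(M)_{\eta_i}=0$ for all $i\notin I$ and $j>p(\eta_i)$.
\end{itemize}
So $\cU$ is a preaisle and (a) holds.
It is bounded because $p$ is.

For (b), note that $\Hom(M,-)$ is left exact on $\cN$.
Take a minimal subobject $N'$ through which the morphism factors.
By minimality, $\Hom(N',L)\to\Hom(M,L)$ is injective for all $L\in\cN$.
For the cocone $M'$ we have an exact sequence
\[\Hom(M,L[-j])\to\Hom(M',L[-j])\to\Hom(N',L[1-j])\to\Hom(M,L[1-j]),\]
which gives $\Hom(M',L[-j])=0$ for $j>0$.
The other conditions above concern points outside the support of $N'$, so they pass from $M$ to $M'$.
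\end{proof}

\subsection{Preaisles which sort points}

\begin{prop}\label{prop-form}
Let $\cU$ be a bounded preaisle which sorts every point of a geometric heart $\cG$.
Then $\cU=\cU(p,I,b)$ for a datum on the model of $\cG$.
\end{prop}
\begin{proof}
For a point $z\in Z$ put
\[p(z)=\max\{j\mid H^j(M)_z\ne0\text{ for some }M\in\cU\}.\]
This function is bounded, and $p(x)\ge p(\eta_i)$ for $x\in C_i$.
Let $\cU_p\supset\cU$ be the preaisle defined by (U1).
By \eqref{eq-top}, $\cO_x[-p(x)]$ is not in $\cU^\perp$.
Hence
\begin{equation}\label{eq-points}
\cO_x[-j]\in\cU\qquad\text{for }j\le p(x).
\end{equation}
Every sheaf in $\cG$ is filtered by sheaves $\cO_x$ and $\cO_{C_i}(m)$ supported in its support.
For a curve $C=C_i$ and $x\in C$ we shall use the triangles
\begin{equation}\label{eq-line}
\cO_x[-1]\to\cO_C(m-1)\to\cO_C(m)\to\cO_x.
\end{equation}

\emph{Step 1. We show $\cU_p[1]\subset\cU$.}
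Let $D$ be an ample effective Cartier divisor which meets $Z$ in finitely many points.
For $M\in\cU$ and $r>0$, the complex $M\Lot\cO_{rD}$ lies in $\cU_p$ and has finite length cohomology.
So it lies in $\cU$ by \eqref{eq-points}.
The triangle $M\Lot\cO_{rD}\to M(-rD)[1]\to M[1]$ then gives $M(-rD)[1]\in\cU$.

Fix a curve $C$ with generic point $\eta$, put $j=p(\eta)$, and choose $M\in\cU$ with $H^j(M)_\eta\ne0$.
Take $a\le j$ with $\cD^{\le a}\subset\cU$.
Resolve $\cO_C$ by finite direct sums of line bundles $\cO(-rD)$, and let $P$ be a sufficiently long brutal truncation of the resolution.
Then $(M\otimes P)[1]\in\cU$, and so $N[1]\in\cU$ for
\[N:=\tau_{\ge a}(M\otimes P)\simeq\tau_{\ge a}(M\Lot\cO_C).\]
The complex $N$ is the pushforward of a bounded complex on $C\simeq\mathbb P^1$, so it is the direct sum of its shifted cohomology sheaves.
Since $H^j(N)_\eta\ne0$, it has a direct summand $\cO_C(m)[-j]$.
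Thus $\cO_C(m)[1-j]\in\cU$.
By \eqref{eq-points} and \eqref{eq-line} the same holds for every $m$.
This proves $\cU_p[1]\subset\cU$.

We record a consequence.
\begin{itemize}
\item[$(*)$] Let $M\in\cU$ and $F\in\cG$. If a morphism $M\to F[-j]$ is surjective on $H^j$ at every point $z$ with $p(z)\le j$, then $F[-j]\in\cU$.
\end{itemize}
Indeed, the cohomology sequence shows that the cocone $M'$ lies in $\cU_p$, and $F[-j]$ is an extension of $M'[1]$ by $M$.

\emph{Step 2. We define $I$.}
In the notation of Step 1, the composite $M\to N\to\cO_C(m)[-j]$ satisfies the hypothesis of $(*)$, because the tensor product is right exact.
So $\cO_C(m)[-j]\in\cU$, and by \eqref{eq-line} this holds for all larger $m$.
Let $I$ be the set of $i$ such that $\cO_{C_i}(m)[-p(\eta_i)]\notin\cU$ for some $m$.

If $p(x)>j$ for some $x\in C$, then $\cO_x[-j-1]\in\cU$, and \eqref{eq-line} gives $\cO_C(m)[-j]\in\cU$ for all $m$.
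Hence $p$ is constant on $C_i$ for $i\in I$.

\emph{Step 3. We define $b$.}
Let $E$ be a component of $C_I$, and put $\cV=(\cU\cap\cD_E)[p(E)]$.
Then $\cD_E^{\le-1}\subset\cV\subset\cD_E^{\le0}$.
By Step 2, every object of $\cD_E^{\le0}$ lies in $\cV$ after twisting by a high power of $\cO(D)$.
Apply this to the finitely many simple objects of a standard heart $(\cG_E)_\xi$.
Twisting only changes the generic parameter $\xi$, so we obtain a standard heart $\cH_0=(\cG_E)_{\xi_0}$ with
\[\cU_{\cH_0}\subset\cV\subset\cD_E^{\le0}\subset\cU_{\cH_0}[-1].\]

Let $\cH_0,\cH_1,\dots$ be the sequence given by Lemma \ref{lem-chain}, and take $\xi_i\in c(\cH_i)$.
By Lemma \ref{lem-slope}(a) we have $\cH_i=(\cG_E)_{\xi_i}$, so $\cT_{\xi_0}\subset\cT_{\xi_i}\subset\cV$.
For each curve $C\subset E$ there are $m,m'$ with $\cO_C(m)\in\cT_{\xi_0}$ and $\cO_C(m')\notin\cV$.
Thus
\[\xi_i(\cO_C(m))>0\ge\xi_i(\cO_C(m'))\qquad\text{for all }i.\]
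So the $\xi_i$ are bounded, and the sequence is finite.
Therefore $\cV$ is the aisle of $(\cG_E)_{\xi_E}$ for every $\xi_E$ in a certain alcove.
Put $b_i=\xi_E(\cO_{C_i}(-1))$ for $C_i\subset E$, so that $\xi_E=\deg_b$ on $\cD_E$.
As alcoves are open, we may choose the $\xi_E$ so that $(p,I,b)$ is a datum.

\emph{Step 4. We show $\cU=\cU(p,I,b)$.}
Let $M\in\cU$, and let $F\ne0$ be a quotient of $H^{p(E)}(M)$ supported on $E$.
By \eqref{eq-quot} and $(*)$ we have $F[-p(E)]\in\cU$.
So $\deg_bF>0$ by Step 3, and $M\in\cU(p,I,b)$.

Conversely, let $M\in\cU(p,I,b)$ and $F=H^j(M)$.
It suffices to prove $F[-j]\in\cU$.
Let $F'\subset F$ be the largest subsheaf vanishing at all $\eta_i$ with $i\in I$ and $p(\eta_i)=j$.
It is filtered by sheaves $\cO_x$ with $p(x)\ge j$, sheaves $\cO_{C_i}(m)$ with $p(\eta_i)>j$, and sheaves $\cO_{C_i}(m)$ with $p(\eta_i)=j$ and $i\notin I$.
Hence $F'[-j]\in\cU$ by \eqref{eq-points} and Steps 1 and 2.
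The quotient $F/F'$ is supported on the components $E$ with $p(E)=j$.
By (U2) and Step 3, $(F/F')[-j]\in\cU$.
\end{proof}

\subsection{The inductive step}

\begin{prop}\label{prop-step}
Let $\cU'=\cU(p,I,b)$ for a datum on some model, and let $\cU$ be a preaisle with $\cU'\subset\cU\subset\cU'[-1]$.
Then $\cU$ sorts every point of some geometric heart.
\end{prop}
\begin{proof}
For a block $\cN$ of the datum, put $\cT_\cN=\{N\in\cN\mid N[-1]\in\cU\}$.
This is closed under extensions, and under quotients because $\cN\subset\cU$.
So it is part of a torsion pair $(\cT_\cN,\cF_\cN)$ of $\cN$.

We claim that $\cF_\cN[-1]\subset\cU^\perp$.
Let $M\in\cU$ and $N\in\cF_\cN$, and take a morphism $M[1]\to N$.
Since $M[1]\in\cU'$, Lemma \ref{lem-block}(b) factors it through a subobject $N'\subset N$, with cocone $M'\in\cU'$.
The triangle $M\to N'[-1]\to M'$ shows that $N'\in\cT_\cN$.
Hence $N'=0$, which proves the claim.

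By Lemma \ref{lem-block}(a), $\cN[j]\subset\cU$ for $j\ge0$ and $\cN[j]\subset\cU^\perp$ for $j\le-2$.
So $\cU$ sorts every object of $\cT_\cN$ and of $\cF_\cN$.
In particular it sorts $\cO_x$ for $x\notin C_I$.
By Proposition \ref{prop-torsion}, for each component $E$ there is a generic $\theta_E$ such that $\cU$ sorts all $\theta_E$-stable objects of $\cH_E$.

Now apply Lemma \ref{lem-glue} to a nef $\theta$ which vanishes exactly on the curves in $I$.
It gives a generic $\theta'$ such that $\cU$ sorts all $\theta'$-stable objects of $\cH$.
These are the points of a geometric heart by Corollary \ref{cor-points}.
\end{proof}

\begin{thm}\label{thm-main}
The bounded preaisles of $\cD$ are exactly the subcategories $\Phi\,\cU(p,I,b)$, where $(W,\Phi)$ is a model and $(p,I,b)$ is a datum on $W$.
\end{thm}
\begin{proof}
These subcategories are bounded preaisles by Lemma \ref{lem-block}, since $\Phi$ and its inverse have finite cohomological amplitude.

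Let $\cU$ be a bounded preaisle, and put $\cU_j=\cU\cap\cD^{\le j}$.
Then $\cU_j\subset\cU_{j+1}\subset\cU_j[-1]$.
For $j\ll0$ we have $\cU_j=\cD^{\le j}$, which comes from a datum on $X$ with $I=\emptyset$.
If $\cU_j$ has the required form, then so does $\cU_{j+1}$ by Propositions \ref{prop-step} and \ref{prop-form}.
Finally $\cU_j=\cU$ for $j\gg0$.
\end{proof}

\section{$t$-structures, bricks and silting complexes}\label{s-app}
We now decide which preaisles are aisles, and then classify bricks and silting complexes.

\subsection{Bounded $t$-structures}
We need some facts about local cohomology.
For $M\in\cD$ and a closed point $x$ there is a triangle
\begin{equation}\label{eq-local}
\mathbf R\Gamma_xM\to M_x\to\bigoplus_{C_i\ni x}M_{\eta_i}.
\end{equation}
The depth $d_x(M)$ is the least $j$ with $H^j_x(M)\ne0$.
It is also the least $j$ with $\Hom(\cO_x[-j],M)\ne0$, and for this $j$ the latter group is the socle of $H^j_x(M)$.
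A nonzero module over the local ring at $\eta_i$ is not finitely generated over the local ring at $x\in C_i$.
So \eqref{eq-local} gives
\begin{equation}\label{eq-depth}
H^j(M)_{\eta_i}\ne0\ \Longrightarrow\ d_x(M)\le j+1\quad\text{for all }x\in C_i.
\end{equation}
Let $\iota$ be the inclusion of $C_i$.
The bounded truncations of $\iota^!M$ are direct sums of shifted sheaves on $\mathbb P^1$.
If $j$ is least with $H^j(M)_{\eta_i}\ne0$, then $H^j(\iota^!M)_{\eta_i}$ is the socle of this module.
Hence there is a morphism
\begin{equation}\label{eq-lift}
\cO_{C_i}(m)[-j]\to M\quad\text{which is injective on $H^j$ at $\eta_i$.}
\end{equation}

\begin{thm}\label{thm-aisle}
Let $\cU=\cU(p,I,b)$.
\begin{itemize}
\item[(a)] $\cU$ is the aisle of a $t$-structure if and only if $p(x)\le p(\eta_i)+1$ for all $i$ and all $x\in C_i$.
\item[(b)] In that case the heart has finite length if and only if $I=\{1,\dots,n\}$, and then it is a shift of a standard heart.
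\end{itemize}
\end{thm}
\begin{proof}
(a) Suppose that $\cU$ is an aisle, and put $j=p(\eta_i)+1$.
Take a triangle $M'\to\cO_{C_i}[-j]\to M''$ with $M'\in\cU$ and $M''\in\cU^\perp$.
Then $H^j(M'')_{\eta_i}\ne0$.
Since $\cO_x[-p(x)]\in\cU$, we obtain $p(x)<d_x(M'')\le j+1$ from \eqref{eq-depth}.

Conversely, assume the inequalities.
Let $\cU_p$ be the preaisle defined by (U1).
We first show $\cD=\cU_p*\cU_p^\perp$.
By the octahedral axiom, it suffices to move a given $M$ into $\cU_p^\perp$ by taking finitely many cones of morphisms from objects of $\cU_p$.

The cone of \eqref{eq-lift} for $j\le p(\eta_i)$ lowers $\sum_i\sum_{j\le p(\eta_i)}\length H^j(M)_{\eta_i}$ by one.
So we may assume that this sum is zero.
For $j\le p(x)$, the inequalities and \eqref{eq-local} then show that $H^j_x(M)$ embeds in $H^j(M)_x$.
Therefore $\sum_x\sum_{j\le p(x)}\length H^j_x(M)$ is finite.
If $d_x(M)\le p(x)$, the cone of a nonzero morphism $\cO_x[-d_x(M)]\to M$ lowers this sum by one.
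So we may also assume $d_x(M)>p(x)$ for all $x$.

If $\iota^!M$ had cohomology in a degree at most $p(\eta_i)$, its lowest cohomology sheaf would have finite length.
This would give $d_x(M)\le p(\eta_i)\le p(x)$ for some $x\in C_i$.
Hence $\Hom(\cO_{C_i}(m)[-j],M)=0$ for all $m$ and all $j\le p(\eta_i)$.
Thus $M\in\cU_p^\perp$.

Since $\cU_p^\perp\subset\cU^\perp$, it remains to show $\cU_p\subset\cU*\cU^\perp$.
Let $M\in\cU_p$, and let $\xi$ be a generic extension of $\deg_b$.
For a component $E$, divide $H^{p(E)}(M)$ by its largest subsheaf vanishing at the generic points of $E$.
The result is supported on $E$; let $F_E$ be its largest quotient in $\cF_\xi$.
Sheaves in $\cF_\xi$ have no nonzero subsheaf of finite length, so the kernel of $H^{p(E)}(M)\to F_E$ has no nonzero map to $\cF_\xi\cap\cG_E$.
By \eqref{eq-quot} we obtain a morphism $M\to\bigoplus_EF_E[-p(E)]$.
Its target lies in $\cU^\perp$, and its cocone lies in $\cU$.

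(b) If $I=\{1,\dots,n\}$, then $p$ is constant and the heart is a shift of $\cG_\xi$ for $\xi=\deg_b$.
The heart $\cG_\xi$ is standard by Lemma \ref{lem-slope}.
Otherwise Lemma \ref{lem-block} shows that the infinitely many objects $\cO_x[-p(x)]$ with $x\notin C_I$ are simple in the heart.
This is impossible for a heart of finite length, as $K$ has finite rank.
\end{proof}

In particular, every autoequivalence of $\cD$ sends $\per X$ to a shift of a standard heart.

The theorem also controls $t$-structures without a support condition.
Let $K_R$ be the Koszul complex on a generating set of $\mfm$, placed in nonpositive degrees.

\begin{cor}\label{cor-whole}
Let $\cU$ be the aisle of a bounded $t$-structure on $\Db(\coh X)\simeq\Db(\md\L)$.
There are a model $(W,\Phi)$, a datum $(p,I,b)$ on $W$, and an extension of $p$ to all points of $W$, such that $\Phi^{-1}\cU$ consists of the $M\in\Db(\coh W)$ satisfying {\rm(U1)} and {\rm(U2)}.
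\end{cor}
\begin{proof}
The simple $\L$-modules lie in $\cU[-a]\cap\cU^\perp[a]$ for some $a$.
So the objects of $\cU$ are uniformly bounded above, and $\cU\cap\cD$ is a bounded preaisle.
Choose a model and a datum for it by Theorem \ref{thm-main}, and suppress $\Phi$.
The points of $W\setminus Z$ are the primes $\mfp\ne\mfm$ of $R$.
For these, let $p(\mfp)$ be the maximum over $M\in\cU$ of $\sup M_\mfp$, the top cohomological degree of $M_\mfp$.

Tensoring with $K_R$ preserves $\cU$.
It changes neither $\sup M_z$ for $z\in Z$, nor the lowest degree of $\RHom(M,N)$ for $N\in\cD$.
By the description in the proof of Lemma \ref{lem-block}, $M$ satisfies (U2) and the part of (U1) on $Z$ if and only if $M\otimes K_R\in\cU$.
So every object of $\cU$ satisfies (U1) and (U2).

Conversely, let $M$ satisfy them, and let $N\in\cU^\perp$.
The complex $\RHom(M,N)$ has positive depth at $\mfm$, because $M\otimes K_R\in\cU$.
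At $\mfp\ne\mfm$ its depth is $\depth N_\mfp-\sup M_\mfp$.
This is at least the depth of $\RHom(M',N)_\mfp$ for an object $M'\in\cU$ with $\sup M'_\mfp=p(\mfp)$, so it is positive too.
Considering an associated prime of the lowest cohomology, we see that $\RHom(M,N)$ is concentrated in positive degrees.
Hence $M\in\cU$.
\end{proof}

We do not determine here which extensions of $p$ occur in Corollary \ref{cor-whole}.

\subsection{Bricks}
Let $\cU$ be a preaisle.
We call a nonzero $S\in\cU$ \emph{simple for $\cU$} if $S[-1]\in\cU^\perp$ and every nonzero morphism $M\to S$ with $M\in\cU$ has its cocone in $\cU$.
By Lemma \ref{lem-block}, the simple objects of the blocks of a datum are simple for its preaisle.

\begin{lem}\label{lem-schur}
A nonzero morphism $S\to S'$ between objects which are simple for $\cU$ is an isomorphism.
\end{lem}
\begin{proof}
Its cocone $M$ lies in $\cU$.
If $M\to S$ were nonzero, its cocone $S'[-1]$ would lie in $\cU\cap\cU^\perp=0$.
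So $S'[-1]\simeq S[-1]\oplus M$, and $M\in\cU\cap\cU^\perp=0$.
\end{proof}

\begin{thm}\label{thm-brick}
Let $S\in\cD$ satisfy $\End(S)=\bC$ and $\Hom(S,S[j])=0$ for $j<0$.
Then a shift of $S$ is a simple object of a standard heart or a point of a geometric heart.
\end{thm}
\begin{proof}
Take $a$ with $S[-1]\in\cD^{\le a}$, and put
\[\cU=\{M\in\cD^{\le a}\mid\Hom(M,S[j])=0\text{ for }j<0\}.\]
This is a bounded preaisle containing $S$.
A nonzero morphism $M\to S$ induces an injection $\End(S)\to\Hom(M,S)$, so the exact sequence in the proof of Lemma \ref{lem-block} shows that $S$ is simple for $\cU$.
By Theorem \ref{thm-main}, $\cU=\cU(p,I,b)$ on some model.

Suppose that $S_{\eta_i}\ne0$ for some $i\notin I$, and let $j$ be its lowest degree.
Then $j\le p(\eta_i)$ by (U1).
Since $S[-1]\in\cU^\perp$, \eqref{eq-lift} gives $j=p(\eta_i)$.
Take $x\in C_i\setminus C_I$.
If $p(x)=j$, there is a nonzero morphism $S\to\cO_x[-p(x)]$ by \eqref{eq-top}.
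If $p(x)>j$, then $p(x)\le d_x(S)\le j+1$ by \eqref{eq-depth}, so there is a nonzero morphism $\cO_x[-p(x)]\to S$.
In both cases Lemma \ref{lem-schur} gives $S\simeq\cO_x[-p(x)]$, which contradicts $S_{\eta_i}\ne0$.

Thus the indecomposable object $S$ is supported at a point $x\notin C_I$ or on a component $E$.
Since $S\in\cU$ and $S[-1]\in\cU^\perp$, it lies in the corresponding block, and it is simple there by Lemma \ref{lem-schur}.
In the first case it is a shift of $\cO_x$.

In the second case, shift $S$ so that it is simple in $\cH_E$.
Its class is primitive.
Choose $\xi^0\in\Theta_1$ with kernel $\bZ[S]$ on $K$, whose restriction to $\cD_E$ lies in the interior of the facet of $c(\cH_E)$ defined by $S$.
Let $\xi$ be generic and close to $\xi^0$, with $\xi(S)>0$.
Then $S$ lies in the standard heart $\cG_\xi$, and $\xi^0$ lies in the closure of $c(\cG_\xi)$.
So $\xi^0$ vanishes on all composition factors of $S$, and their classes are positive multiples of $[S]$.
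Hence $S$ is simple in $\cG_\xi$.
\end{proof}

\subsection{Silting complexes}
We refer to \cite{AI} for silting complexes and their mutation.

\begin{cor}\label{cor-silting}
Every basic silting complex $T\in\Kb(\proj\L)$ is obtained from a shift of $\L$ by finitely many irreducible left and right mutations.
\end{cor}
\begin{proof}
By \cite{HKM}, $T$ defines a $t$-structure on the unbounded derived category of $\L$.
Its aisle consists of the $M$ with $\Hom(T,M[j])=0$ for $j>0$, and $\Hom(T,-)$ identifies its heart with the module category of $\End(T)$.
An object $M$ lies in $\cD$ if and only if $\bigoplus_j\Hom(T,M[j])$ has finite length over $R$.
So the $t$-structure restricts to a bounded one on $\cD$ whose heart has finite length.
Let $\cU_T$ be its aisle.

By Theorems \ref{thm-main} and \ref{thm-aisle}, this heart is a shift of a standard heart.
A mutation functor or its inverse sends the free module to an irreducible mutation of the free module.
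Hence $\cU_T=\cU_{T'}$ for an iterated irreducible mutation $T'$ of a shift of $\L$.

We have $T'\otimes K_R\in\cU_{T'}=\cU_T$.
By Nakayama's lemma, $\Hom(T,T'[j])=0$ for $j>0$.
The same holds with $T$ and $T'$ exchanged.
Since this relation is a partial order on basic silting complexes \cite{AI}, we obtain $T\simeq T'$.
\end{proof}

\section{Reduction theorem}\label{s-reduction}
In this section $\L$ is any module-finite algebra over a commutative noetherian local ring $(R,\mfm)$.
Let $\cD(\L)\subset\Db(\md\L)$ consist of the complexes with finite length cohomology.
Bounded preaisles are defined using the standard $t$-structure.

The next theorem is a version of \cite[Theorem 5.4]{K} with no restriction on amplitude.
For silting complexes the corresponding reduction is due to Gnedin \cite{Gn} and Eisele \cite{E}.
Stability conditions were transported along the inclusion of a fibre in \cite{MMS}.

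\begin{thm}\label{thm-reduction}
Let $g\in\mfm$ be a non-zero-divisor on $\L$, and let $i_*:\cD(\L/g\L)\to\cD(\L)$ be restriction of scalars.
Then $\cU\mapsto i_*^{-1}\cU$ is an isomorphism from the poset of bounded preaisles of $\cD(\L)$ to that of $\cD(\L/g\L)$.
\end{thm}
\begin{proof}
Put $i^*=(\L/g\L)\Lot_\L-$.
Both $i_*$ and $i^*$ preserve the top cohomological degree, so inverse images of bounded preaisles are bounded preaisles.
We show that the two inverse image maps are mutually inverse, using the standard triangles
\[M\xrightarrow{g}M\to i_*i^*M\to M[1],\qquad N[1]\to i^*i_*N\to N\to N[2].\]

Let $\cU$ be a bounded preaisle of $\cD(\L)$.
If $M\in\cU$, then $i_*i^*M\in\cU$.
If $i_*i^*M\in\cU$, then the cone of $g^r$ on $M$ lies in $\cU$ for every $r$, by the octahedral axiom.
For large $r$ this cone is $M\oplus M[1]$, so $M\in\cU$.

Let $\cV$ be a bounded preaisle of $\cD(\L/g\L)$.
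If $N\in\cV$, then $i^*i_*N\in\cV$.
If $i^*i_*N\in\cV$, then $N[r+2]\in\cV$ implies $N[r]\in\cV$ for every $r\ge0$.
Since $N[r]\in\cV$ for large $r$, we get $N\in\cV$.
\end{proof}

For a flopping contraction and a general $g$, the algebra $\L/g\L$ is a contracted preprojective algebra \cite{IW}.
So the poset described in Theorem \ref{thm-main} depends only on the marked Dynkin diagram of the flop.
It is also the poset of bounded preaisles for every noetherian algebra which reduces to that contracted preprojective algebra modulo a regular sequence.

\section{Examples}

\begin{example}
Let $Z$ be irreducible, for instance a single flopping curve of any length.
If $I=\{1\}$, the heart is a shift of a standard heart.
If $I=\emptyset$, we may shift so that $p(\eta_1)=0$, and a $t$-structure is then given by an arbitrary function $p$ from the closed points to $\{0,1\}$.
Thus, up to shift and mutation functors, every heart is either a category of finite length modules, or the category $\coh_ZW$ tilted at a set of points, where $W$ is $X$ or its flop.
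\end{example}

\begin{example}\label{ex-chain}
Let $Z$ be a chain of three curves $C_1,C_2,C_3$.
Put $I=\emptyset$, $p(\eta_i)=i$, and $p(x)=\max\{i\mid x\in C_i\}$.
By Theorem \ref{thm-aisle} this gives a bounded $t$-structure.
Its heart $\cA$ contains $\cO_x[-1]$ for general $x\in C_1$, and $\cO_y[-3]$ for $y\in C_3$.

Let $\cH$ be any standard heart.
Its tilting complex $T$ is a perfect complex on $X$ which is generically a nonzero vector bundle in degree zero.
By semicontinuity, $\Hom(T,\cO_x)\ne0$ for every closed point $x$.
So objects of $\cA$ have $\cH$-cohomology in degree $1$ and in degree $3$.
Therefore $\cA$ is not the tilt of any finite length heart at a torsion pair.
\end{example}

\end{document}
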